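\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fR}{\mathfrak R}
\newcommand{\fS}{\mathfrak S}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Pic}{Pic}
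\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}

\title[Double mirrors of Picard number one]{Double mirror Calabi--Yau manifolds of Picard number one in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $d\geq 3$ we construct pairs of Calabi--Yau $d$-folds with Picard group $\ZZ$ which are derived equivalent, $\LL$-equivalent and deformation equivalent, but not birational. They are linear sections of $OG(2,d+5)$, and their equations differ by one sign. The equivalence comes from a series of flops, for which we construct a window of matrix factorizations by a sequence of mutations. For $d=3$ we obtain a double mirror pair of threefolds of degree $72$.
\end{abstract}

\maketitle

\section{Introduction}

Derived equivalent Calabi--Yau manifolds need not be birational. The flexible ways of producing examples work fiber by fiber over a base, and force the Picard number to be at least two. A manifold of Picard number one has no fibration and no flop, and its Fourier--Mukai partners have been found one at a time. In this paper we give a single construction which produces such partners in all dimensions $d\geq3$.

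\subsection*{Flops and derived categories}
Bondal--Orlov and Kawamata conjectured that flops of smooth varieties induce derived equivalences \cite{BO,Kaw}. For flops between total spaces of vector bundles, such an equivalence has consequences for compact varieties: if it is compatible with the fiberwise linear functions, it relates the zero loci of sections of the dual bundles (see \cite{Ueda}). The simple flops attached to Kanemitsu's roofs \cite{Kan} are the main source of examples. Rampazzo and Xie \cite{RX} treated the roof of type $D_5$, obtaining both a flop equivalence and a pair of Calabi--Yau fivefolds. Roofs are now classified \cite{RZ}, and their Calabi--Yau pairs occur only in a sparse set of dimensions, which does not contain four. We therefore use flops which are not simple.

\subsection*{Double mirrors of Picard number one}
We work over $\CC$. A \emph{Calabi--Yau $d$-fold} is a smooth projective variety $Y$ of dimension $d$ with $\omega_Y\simeq\Oc_Y$ and $H^i(\Oc_Y)=0$ for $0<i<d$. As in \cite{RX}, two of them are \emph{double mirrors} if they are derived equivalent and not birational.

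In Picard number one, four families of threefold pairs appear in the literature: the Pfaffian--Grassmannian pair \cite{BC}, the Hosono--Takagi pair \cite{HT}, the intersections of two Grassmannians \cite{OR,BCP}, and the pair of \cite{KRS}, whose authors ask whether it is the last one. Fivefold pairs are given in \cite{Man,RX}. The non-birational pairs of dimension $k^2-1$ in \cite{Ram} are expected to be double mirrors as well. In Picard number two, Rampazzo and Zhang constructed double mirrors in every dimension $d\geq4$ from families of roofs \cite[Theorem E]{RZ}.

\medskip
Let $V$ be a vector space of dimension $n\geq8$ with a nondegenerate symmetric bilinear form $q$. Let $Z=OG(2,V)$, with tautological bundle $\Uc$ and quotient bundle $\Qc=V/\Uc$. Let $X_+$ and $X_-$ be two copies of $\Tot_Z\Qc(-1)$. A general point of $X_+$ consists of an isotropic plane $U$, a three-dimensional space $\Lambda\supset U$, and a generator of $\det\Lambda$. The form $q|_\Lambda$ has rank two, so $\Lambda$ contains exactly one other isotropic plane. Replacing $U$ with that plane defines a birational map $\mu:X_+\dashrightarrow X_-$.

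Put $B=\wedge^3V^\vee\oplus V^\vee$. An element $(\omega,\alpha)\in B$ defines two sections $\sigma_\pm$ of $\Qc^\vee(1)$ by
\begin{equation}\label{eq:sections}
\sigma_\pm(u_1,u_2;v)=\omega(u_1,u_2,v)\pm\bigl(\alpha(u_1)q(u_2,v)-\alpha(u_2)q(u_1,v)\bigr),
\end{equation}
where $u_1,u_2\in U$ and $v\in V/U$. Viewing $\sigma_\pm$ as a function on $X_\pm$, we get morphisms $X_\pm\to B^\vee$. They are equivariant for the scaling action of $\CC^*$.

\begin{theorem}\label{thm:flop}
The map $\mu$ is a flop over $B^\vee$. There is an equivalence
\[
D^b([X_+/\CC^*])\simeq D^b([X_-/\CC^*])
\]
which is linear over $[B^\vee/\CC^*]$.
\end{theorem}

Since $X_+$ and $X_-$ are abstractly isomorphic, the content of the theorem is the linearity. It leads to our main result.

\begin{theorem}\label{thm:pairs}
Let $d\geq3$ and $n=d+5$. For general $(\omega,\alpha)\in B$, the zero loci $Y_\pm\subset OG(2,V)$ of $\sigma_\pm$ have the following properties:
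\begin{enumerate}
\item they are deformation equivalent Calabi--Yau $d$-folds with $\Pic(Y_\pm)=\ZZ\cdot\Oc(1)$;
\item $D^b(Y_+)\simeq D^b(Y_-)$;
\item $([Y_+]-[Y_-])\,\LL^{d+2}=0$ in the Grothendieck ring of varieties;
\item $Y_+$ and $Y_-$ are not birational.
\end{enumerate}
\end{theorem}

For $\alpha=0$ the two varieties coincide. They then parametrize the isotropic lines in the congruence defined by $\omega$, which is studied in \cite{DFMR}. For $d=3$ this special member is No.~18 of \cite[Table 1]{IIM}, with $H^3=72$, $c_2\cdot H=96$ and $c_3=-72$. Our threefolds thus belong to none of the four families above. To our knowledge, the case $d=4$ gives the first double mirror fourfolds of Picard number one.

The proof of Theorem \ref{thm:flop} uses window categories \cite{Seg,HL,BFK,ADS}. Non-abelian models related to ours appear for a Grassmannian roof in \cite{KR,DHKR}. Our representation is not quasi-symmetric, so the general results of \cite{SVdB,HLS} do not apply. We borrow from them the removal of extremal weights by Koszul complexes, and we use Teleman's weight argument \cite{Tel} for local cohomology. The particular feature of our window is that it restricts the weights of a factorization at two points: the origin, and a point where the Lagrange multiplier has rank one. The argument is specific to this series, and we make no claim about the flop conjecture in general.

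\section{The flop of isotropic planes}

\subsection{Orthogonal Grassmannians and the two quotients}
Recall that $\dim Z=2n-7$, $\omega_Z=\Oc(3-n)$ and $H^2(Z,\ZZ)=\ZZ\cdot c_1(\Oc(1))$. The bundle $\Ec=\Qc^\vee(1)$ has rank $n-2$ and determinant $\Oc(n-3)$. It is globally generated by $\wedge^3V^\vee$. Hence $X_\pm$ has trivial canonical bundle and is projective over $B^\vee$.

Let $S$ be a vector space with basis $s_1,s_2,s_3$. Let $G=GL(S)\times\CC^*$, and let $\chi$ be the standard character of the second factor. Consider the representation
\[
R=\Hom(S,V)\oplus(S^\vee\otimes\chi)\oplus(S^\vee\otimes\chi^{-1})\oplus\Sym^2S,
\]
whose points we write as $(x,e,f,p)$. On $\fR=[R/G]$ we have the function
\[
W=\langle p,\ x^*q-e\otimes f-f\otimes e\rangle .
\]
Differentiating with respect to $p$ and $f$, we see that $\Crit(W)$ satisfies
\begin{align}
x^*q&=e\otimes f+f\otimes e,\label{eq:quadric}\\
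p(e)&=0.\label{eq:pe}
\end{align}
Define two open substacks:
\[
\fR_+=\{e\neq0,\ x|_{\ker e}\text{ injective}\},\qquad
\fR_-=\{f\neq0,\ x|_{\ker f}\text{ injective}\}.
\]
They are exchanged by the symmetry $e\leftrightarrow f$, $\chi\leftrightarrow\chi^{-1}$. The sections
\[
h_{\omega,\alpha}=x^*\omega-x^*\alpha\wedge e\wedge f
\]
of $\det S^\vee$ define a morphism $h:\fR\to[B^\vee/\CC^*]$.

\begin{lemma}\label{lem:quotients}
In $\fR_\pm\cap\{p=0\}$, Equation \eqref{eq:quadric} is a regular section of $\Sym^2S^\vee$ with zero locus $[X_\pm/\CC^*]$. On this locus $h_{\omega,\alpha}=\sigma_\pm$. The induced birational map is $\mu$, and it is a flop.
\end{lemma}

\begin{proof}
Let $e\neq0$ and $U=\ker e$. The map $f\mapsto e\otimes f+f\otimes e$ is an isomorphism onto the space of symmetric forms vanishing on $U$. So \eqref{eq:quadric} says that $x(U)$ is isotropic, and it determines $f$. The group $SL(S)\times\CC^*$ acts freely. In the quotient, what remains is the plane $x(U)\in Z$ and the vector $\wedge^3x\in\det x(U)\otimes V/x(U)$. This gives $X_+$, which has the expected dimension, with its scaling action.

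If $e(v)=1$, then $f(u)=q(xu,xv)$ for $u\in U$. This gives $h_{\omega,\alpha}=\sigma_+$. Exchanging $e$ and $f$ gives $X_-$ and $\sigma_-$.

The two isotropic planes of $x(S)$ are $x(\ker e)$ and $x(\ker f)$, so the birational map is $\mu$. If $e,f\ne0$, then \eqref{eq:quadric} implies $\ker x\subset\ker e\cap\ker f$. Hence $\mu$ is an isomorphism outside $\{f=0\}\subset X_+$ and $\{e=0\}\subset X_-$, and these loci have codimension three. Finally, $\chi$ restricts to $\Oc(1)$ on $X_+$ and to $\Oc(-1)$ on $X_-$.
\end{proof}

\subsection{Matrix factorizations and the window}
Let an additional torus $\CC^*_R$ act with weight two on $p$ and trivially on $x,e,f$. We write $D(\fR,W)$ for the idempotent complete dg category of $\CC^*_R$-graded matrix factorizations, and use the same notation for open substacks. See \cite{Seg,ADS} for the definitions.

Morphisms from $F$ to $F'$ are computed by the complex of vector bundles $\Hc om(F,F')$. Factorizations are locally contractible outside $\Crit(W)$. An equivariant coherent sheaf annihilated by $W$ defines a factorization, whose derived fibers are computed by a spectral sequence from the Tor groups of the sheaf. We use three standard results.

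\begin{enumerate}
\item[(F1)] \emph{Kn\"orrer periodicity} \cite{Isik,Shi,Hir}. By Lemma \ref{lem:quotients}, there are equivalences $D(\fR_\pm,W)\simeq D^b([X_\pm/\CC^*])$, linear over $\fR_\pm\cap\{p=0\}$. They send $\Oc_{\{p=0\}}$ to a shifted line bundle.
\item[(F2)] \emph{The abelian window} \cite{Seg,BFK}. Every factorization on $\{e\neq0\}$ extends to a factorization on $\fR$ whose $\chi$-weights along $\{e=f=0\}$ lie in $\{-1,0,1\}$.
\item[(F3)] \emph{Perturbation of resolutions} \cite{Seg,ADS}. Let $\Tc$ be an equivariant vector bundle without higher self-extensions. Suppose that the sheaf underlying a factorization has a finite equivariant resolution by sums of shifts of summands of $\Tc$. Then the factorization is isomorphic to one whose underlying bundle is such a sum.
\end{enumerate}

Let $T\subset G$ be the diagonal torus. We write a cocharacter of $T$ as $\lambda=(\lambda_1,\lambda_2,\lambda_3;c)$, where $\lambda_i$ is its weight on $s_i^\vee$ and $c$ is its weight on $\chi$. Thus it scales the components of a point of $R$ with the following weights:
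\begin{equation}\label{eq:weights}
x_i=x(s_i):\ \lambda_i,\qquad e_i:\ \lambda_i+c,\qquad f_i:\ \lambda_i-c,\qquad p_{ij}:\ -\lambda_i-\lambda_j .
\end{equation}
Let $z\in W^{-1}(0)$ be fixed by $\lambda$. The \emph{$\lambda$-weights of $F$ at $z$} are the weights of $\lambda$ on the cohomology of the $2$-periodic complex $F|_z$. For a character of $T$, we denote by $m$ its value on $(2,-1,-1;0)$, and by $a$ its value on $(0,0,0;1)$. Set
\[
z_0=(0,0,0,s_2^2)\in R,\qquad t_1=\lceil n/2\rceil,\qquad t_{-1}=\lfloor n/2\rfloor+1 .
\]
Note that $t_1+t_{-1}=n+1$ and $|t_1-t_{-1}|\leq1$.

\begin{definition}
The \emph{window} $\Wc\subset D(\fR,W)$ is the full subcategory of objects $F$ satisfying the following two conditions.
\begin{enumerate}
\item[(W1)] Every $T$-weight of $F$ at the origin satisfies one of:
\[
\begin{array}{lcl}
a=-1&\text{and}&-n-1\leq m\leq n+1,\\
a=0&\text{and}&-n-2\leq m\leq n+1,\\
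a=1&\text{and}&-n\leq m\leq n.
\end{array}
\]
\item[(W2)] The $(1,0,-1;1)$-weights of $F$ at $z_0$ lie in $[-t_{-1},t_1]$.
\end{enumerate}
\end{definition}

This is a thick subcategory, stable under tensoring with powers of $\det S$. It is therefore linear over $[B^\vee/\CC^*]$ through $h$.

\subsection{Cohomology computations}
In this subsection we show that $\Wc$ embeds in the categories of both sides of the flop. Fix $F,F'\in\Wc$ and put $H=\Hc om(F,F')$.

\begin{lemma}\label{lem:widths}
At a point fixed by $\lambda$, the $\lambda$-weights of $H$ have absolute value at most:
\[
\begin{array}{cl}
2&\text{if }\lambda=(0,0,0;\pm1),\\
2n+3&\text{if }\lambda=(2,-1,-1;0),\\
2n+5&\text{if }\lambda=(2,-1,-1;\pm2)\text{ or }(1,1,-2;\pm2),\\
n+1&\text{if }\lambda=(1,0,-1;\pm1)\text{ and }p_{22}\neq0 .
\end{array}
\]
\end{lemma}

\begin{proof}
By (W1), the weights of $F$ and $F'$ at the origin satisfy
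\[
m\in[-n-2,n+1],\qquad m+2a\in[-n-3,n+2],\qquad m-2a\in[-n-2,n+3].
\]
Together with the Weyl group symmetry, this gives the first three bounds at the origin. The transposition of $s_1$ and $s_3$ fixes $z_0$ and conjugates $(1,0,-1;-1)$ to $-(1,0,-1;1)$. So (W2) gives the last bound at $z_0$.

On the fixed locus $R^\lambda$, the set of points where a given weight occurs is closed and invariant under $T\times\CC^*_R$. Every orbit of this torus has the origin in its closure. If $p_{22}\neq0$, the closure also contains $z_0$.
\end{proof}

The next lemma is the weight argument of \cite{Tel,HL}. We will apply it to substacks which are not Kempf--Ness strata, so we include the proof.

\begin{lemma}\label{lem:teleman}
Let $\fA=[A/P]$ be a smooth closed substack of a smooth quotient stack, with $A$ affine and normal bundle $N$. Let $\lambda$ be a cocharacter of $P$ with weights $\geq0$ on $\CC[A]$ and $\leq0$ on $\operatorname{Lie}P$. Assume that along $A^\lambda$ the weights of $N$ are $\geq0$, with sum $\nu$. Let $K$ be a factorization of the zero function whose $\lambda$-weights at all points of $A^\lambda$ are $>-\nu$. Then $R\Gamma_{\fA}(K)=0$.
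\end{lemma}

\begin{proof}
The local cohomology has an exhaustive increasing filtration. Up to shift, its graded pieces are $R\Gamma(\fA,K_k)$, where $K_k=K|_{\fA}\otimes\Sym^kN\otimes\det N$ and $k\geq0$. The summands of $K_k|_{A^\lambda}$ of weight $\leq0$ have exact fibers, hence are locally contractible.

Filter $\Gamma(A,K_k)$ by the powers of the ideal of $A^\lambda$. This ideal is generated in positive weights, so the filtration is finite in weights $\leq0$. It follows that $\Gamma(A,K_k)$ is acyclic in weights $\leq0$. The Chevalley--Eilenberg complex of the unipotent radical of $P$ only adds weights $\geq0$. Taking invariants under a Levi subgroup containing $\lambda$, we get $R\Gamma(\fA,K_k)=0$.
\end{proof}

\begin{proposition}\label{prop:faithful}
Both restriction functors $\Wc\to D(\fR_\pm,W)$ are fully faithful.
\end{proposition}

\begin{proof}
We use only the bounds of Lemma \ref{lem:widths}. They are invariant under $c\mapsto-c$, so it is enough to treat $\fR_+$.

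Call a locally closed substack \emph{negligible} for a complex if the local cohomology of the complex along it vanishes. If a substack is divided into a closed part and its complement, and two of these three are negligible, then so is the third. For $H$, negligibility depends only on the intersection with $\Crit(W)$. Write $U=\ker e$ when $e\neq0$. We must show that the following are negligible for $H$:
\[
\{e=0\},\qquad\{e\neq0,\ x|_U=0\},\qquad\{e\neq0,\ \rk x|_U=1\}.
\]

Let $\pi:\fF\to\fR$ be the $\PP^2$-bundle of lines $\ell\subset S$. Let $\bar p$ be the image of $p$ in $\Sym^2(S/\ell)$, and put
\[
\fA=\{x|_\ell=e|_\ell=f|_\ell=0\}\subset\fF,\qquad H_i=\pi^*H\otimes\Omega^i_\pi\quad(0\leq i\leq2).
\]
We apply Lemma \ref{lem:teleman} to the six substacks in the following table. The first two lie in $\fR$, and we take $K=H$. The other four lie in $\fF$, and we take $K=H_i$. Each is closed in the open substack defined by the inequalities in its description.
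\[
\begin{array}{c|l|c|c|c}
&\text{substack}&\lambda&\nu&\text{weights of }K\\ \hline
1&e=0&(0,0,0;1)&3&\geq-2\\
2&e\neq0,\ x|_U=0,\ p(e)=0&(1,1,-2;2)&2n+6&\geq-2n-5\\
3&\fA,\ \bar p=0&(2,-1,-1;0)&2n+10&\geq-2n-9\\
4&\fA,\ \bar p=0,\ e=0&(2,-1,-1;2)&2n+12&\geq-2n-11\\
5&\fA,\ e\neq0,\ \bar p\neq0,\ \bar p(e)=0&(1,0,-1;1)&n+5&\geq-n-4\\
6&e\neq0,\ e|_\ell=0,\ x|_U=0,\ p(e)=0&(1,1,-2;2)&2n+9&\geq-2n-8
\end{array}
\]
To check the hypotheses, normalize $\ell=\langle s_1\rangle$ in rows 3--6, and $e=s_3^\vee$ in rows 2, 5 and 6. Let $P$ be the stabilizer of the normalized data. It contains $\lambda$, and $\operatorname{Lie}P$ has weights $\leq0$. The variety $A$ is an affine space, except in row 5, where it is the open subset $p_{22}\neq0$ of an affine space. By \eqref{eq:weights}, the normal directions and their weights are as follows, each $x_i$ counting $n$ times:
\[
\begin{array}{c|l|l}
1&e_1,e_2,e_3&1,1,1\\
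2&x_1,x_2,\ p_{13},p_{23},p_{33}&1,1,\ 1,1,4\\
3&x_1,\ e_1,\ f_1,\ p_{22},p_{23},p_{33}&2,\ 2,\ 2,\ 2,2,2\\
4&x_1,\ e_1,e_2,e_3,\ f_1,\ p_{22},p_{23},p_{33}&2,\ 4,1,1,\ 0,\ 2,2,2\\
5&x_1,\ e_1,\ f_1,\ p_{23},p_{33}&1,\ 2,\ 0,\ 1,2\\
6&x_1,x_2,\ e_1,\ p_{13},p_{23},p_{33}&1,1,\ 3,\ 1,1,4
\end{array}
\]
All directions tangent to $A$ have weight $\leq0$. The last column of the first table follows from Lemma \ref{lem:widths}, since $\Omega_\pi$ has weights $\lambda_2-\lambda_1$ and $\lambda_3-\lambda_1$. Hence all six substacks are negligible.

By rows 1 and 2 and by \eqref{eq:pe}, it remains to treat the locus where $x|_U$ has rank one. We first work with the complexes $H_i$. Rows 3 and 4 show that $\fA\cap\{e\neq0,\bar p=0\}$ is negligible. Row 5 and \eqref{eq:pe} show the same for $\fA\cap\{e\neq0,\bar p\neq0\}$. So $\fA\cap\{e\neq0\}$ is negligible. On $\Crit(W)\cap\{e\neq0\}$, Equation \eqref{eq:quadric} gives
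\begin{equation}\label{eq:automatic}
x|_\ell=e|_\ell=0\quad\Longrightarrow\quad f|_\ell=0 .
\end{equation}
Hence row 6 shows that $\fA\cap\{e\neq0,x|_U=0\}$ is negligible. We conclude that
\[
\fA'=\fA\cap\{e\neq0,\ x|_U\neq0\}
\]
is negligible for every $H_i$.

On $\fA'$ we have $\ell=\ker(x|_U)$. So $\pi$ maps $\fA'$ isomorphically onto a smooth closed substack $\fS$ of $\{e\neq0,x|_U\neq0\}$, of some codimension $r$. The relative de Rham differential and the residue give an exact sequence of quasi-coherent sheaves
\[
0\to\pi_*\Hc^{r+2}_{\fA'}(\Oc)\to\pi_*\Hc^{r+2}_{\fA'}(\Omega^1_\pi)\to\pi_*\Hc^{r+2}_{\fA'}(\Omega^2_\pi)\to\Hc^r_{\fS}(\Oc)\to0 .
\]
Indeed, in local coordinates this is $\Hc^r_{\fS}(\Oc)$ tensored with the augmented de Rham complex of the delta module on $\mathbb A^2$. Tensoring with $H$, we see that $\fS$ is negligible for $H$. By \eqref{eq:automatic}, $\fS$ and $\{e\neq0,\rk x|_U=1\}$ have the same intersection with $\Crit(W)$.
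\end{proof}

\subsection{The mutations}
We now construct enough objects of $\Wc$. We start from a smaller model, which describes $Z$. Let $U=\langle s_1,s_2\rangle$ and
\[
R_0=\Hom(U,V)\oplus\Sym^2U,\qquad\fR_0=[R_0/GL(U)],\qquad W_0=\langle p,x^*q\rangle .
\]
Let $\fR_0^\circ$ be the open substack where $x$ is injective. It is the total space of $\Sym^2\Uc$ over $G(2,V)$. We write weights of $GL(U)$ as $b=(b_1,b_2)$, where $s_1^\vee$ has weight $(1,0)$. Put $J=[3-t_{-1},t_1]$, an interval of length $n-2$.

\begin{proposition}\label{prop:mutations}
For $k\gg0$, the factorization $\Oc_{\{p=0\}}(k)$ on $\fR_0^\circ$ is the restriction of a factorization $F_0$ on $\fR_0$ such that:
\begin{enumerate}
\item[(a)] its weights at the origin satisfy $3-n\leq b_1+b_2\leq n+2$;
\item[(b)] its $(1,0)$-weights at the point $(0,s_2^2)$ lie in $J$;
\item[(c)] its weights at the origin satisfy $2-n\leq2b_1-b_2\leq n$.
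\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: the starting point.}
Let $\Tc$ be the sum of the Schur bundles $\Sigma^b\Uc^\vee$ with $b\in J^2$. This is a twist of Kapranov's tilting bundle on $G(2,V)$ \cite{Kap}. Every summand of $\Tc^\vee\otimes\Tc\otimes\Sym(\Sym^2\Uc^\vee)$ has $b_2\geq2-n$, so it has no higher cohomology by Bott's theorem. Hence $\Tc$ is tilting on $\fR_0^\circ$.

For $k\gg0$, the sheaf $\Oc_{\{p=0\}}(k)$ has a finite resolution by sums of summands of $\Tc$. By (F3), it is isomorphic to a factorization built from these summands. This factorization extends to $\fR_0$, since the complement of $\fR_0^\circ$ has codimension at least two. All its weights lie in $J^2$, so it satisfies (a) and (b).

For a dominant weight $b$ put
\[
\delta_+(b)=2b_1-b_2-n,\qquad\delta_-(b)=b_1-2b_2-n+2,\qquad\delta(b)=\max(\delta_+(b),\delta_-(b)).
\]
Condition (c) says that all highest weights at the origin have $\delta\leq0$. Suppose that $F$ satisfies (a), (b) and the following condition:
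\begin{enumerate}
\item[(c$'$)] every highest weight of $F$ at the origin with $\delta>0$ lies in $J^2$.
\end{enumerate}
Choose a highest weight $b$ with $\delta(b)$ maximal, and suppose $\delta(b)>0$. We will remove $b$, introducing only highest weights with smaller $\delta$. The modification will preserve (a), (b), (c$'$) and the restriction to $\fR_0^\circ$. Finitely many such modifications then prove the proposition.

We have $\delta_+(b)-\delta_-(b)=b_1+b_2-2$. In Steps 2--4 we assume $b_1+b_2\geq3$, so that $\delta(b)=\delta_+(b)$. From $b_2=2b_1-n-\delta(b)$ and $2b_1\leq n+1$ we get
\begin{equation}\label{eq:b}
b_2\leq0,\qquad b_2<b_1 .
\end{equation}

\textbf{Step 2: a Koszul object and its weights at the origin.}
Let $C\subset R_0\times\PP(U)$ be the locus where $x|_\ell=0$ and $p$ maps to zero in $\Sym^2(U/\ell)$. The function $W_0$ vanishes on $C$. Let $\Oc(b)$ be the homogeneous line bundle on $\PP(U)$ with weight $b$ at $\ell=\langle s_1\rangle$. Let $K$ be the pushforward of $\Oc_C(b)$ to $\fR_0$. It restricts to zero on $\fR_0^\circ$.

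The Koszul resolution of $\Oc_C(b)$ has weights $(b_1-i,b_2+2j)$, with $0\leq i\leq n$ and $0\leq j\leq1$. Apply Bott's theorem on $\PP(U)$. The term $i=j=0$ contributes one copy of $\Sigma^bU^\vee$ to the fiber of $K$ at the origin. Every other highest weight $b'$ is of one of two kinds.
\begin{itemize}
\item $b'=(b_1-i,b_2+2j)$ with $(i,j)\neq(0,0)$. Since $b'$ is dominant, it lies in $J^2$. Both $\delta_+$ and $\delta_-$ are smaller at $b'$ than at $b$.
\item $b'=(b_2+2j-1,b_1-i+1)$. Then $\delta_-(b')\leq1-\delta(b)\leq0$. Moreover $\delta_+(b')\leq2b_2-b_1+1\leq0$ by \eqref{eq:b}.
\end{itemize}
In both cases $b_1'+b_2'$ lies in $[b_1+b_2-n,\,b_1+b_2+2]\subset[3-n,n+1]$. Thus $K$ satisfies (a) and (c$'$).

\textbf{Step 3: the weights at the point of rank one.}
By conjugation, we may check (b) for the cocharacter $(0,1)$ at $(0,s_1^2)$. The fiber of $C$ over this point is the double point $\Delta\subset\PP(U)$ supported at $\langle s_1\rangle$. The Tor sheaves of $\Oc_C(b)$ along this fiber are $\wedge^i(V^\vee\otimes\ell)\otimes\Oc_\Delta(b)$. Their weights are $b_2$ and $b_2+1$. These lie in $J$ by \eqref{eq:b}, so $K$ satisfies (b).

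\textbf{Step 4: removing $b$.}
Choose a minimal model $F=M\otimes\Oc$, that is, one whose differential vanishes at the origin. Let $M_b\subset M$ be the weight space of $b$. The cocharacter $(2,-1)$ takes its maximal weight on $M_b$. It has negative weight on the unipotent radical of the stabilizer of $\langle s_1\rangle$, so the projection $M\to M_b$ is equivariant for this stabilizer.

The same cocharacter has positive weights on the coordinate functions $x_2,p_{11},p_{12}$ of the fiber of $C$ over $\langle s_1\rangle$. So, on this fiber, the differential of $F$ has no component with values in $M_b$. The projection therefore defines a closed morphism $F|_C\to\Oc_C(b)\otimes M_b$, where $M_b$ is now viewed as a graded multiplicity space. By adjunction we obtain
\[
F\longrightarrow K\otimes M_b .
\]
At the origin, this is an isomorphism on the $\Sigma^bU^\vee$-isotypic components. By Steps 2 and 3, its cocone is the required modification.

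\textbf{Step 5: the dual case.}
If $b_1+b_2\leq2$, apply the duality $F\mapsto F^\vee\otimes(\det U^\vee)^2$, which changes the sign of $W_0$. It replaces a highest weight $b$ by $(2-b_2,2-b_1)$ and exchanges $\delta_+$ with $\delta_-$. It replaces $J$ by $2-J$, and the interval in (a) by $[2-n,n+1]$. The chosen weight now satisfies $b_1+b_2\geq2$, and still $2b_1\leq n+1$. Steps 2--4 apply, the new values of $b_1'+b_2'$ lying in $[2-n,n+1]$. We then dualize back.
\end{proof}

\begin{proposition}\label{prop:lift}
For $k\gg0$, the factorization $\Oc_{\{p=0\}}\otimes\det(\ker e)^{-k}$ on $\fR_+$ is the restriction of an object of $\Wc$.
\end{proposition}

\begin{proof}
\textbf{Step 1: the construction.}
Let $j$ be the embedding of $\{e\neq0,p(e)=0\}$ in $\{e\neq0\}$. On its source $p$ lies in $\Sym^2(\ker e)$. Hence there is a smooth morphism $\rho$ to $\fR_0$, given by $(\ker e,x|_{\ker e},p)$, with $\rho^*W_0=j^*W$. Take $F_0$ as in Proposition \ref{prop:mutations}. By (F2), extend $j_*\rho^*F_0$ to a factorization $F$ on $\fR$ whose weights at $0$ and at $z_0$ have $|a|\leq1$. It has the required restriction to $\fR_+$. We show that $F\in\Wc$.

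At $e=s_3^\vee$, the weights of $F$ are sums of a weight of $F_0$ and a weight of the exterior algebra of the conormal bundle of $j$. The conormal weights are $\lambda_i-c$. For the cocharacters $(2,-1,-1;1)$, $(1,1,-2;2)$ and $(1,0,-1;1)$, the exterior algebra thus contributes weights in $[-4,1]$, $[-6,0]$ and $[-3,0]$, respectively. Adding the intervals of (c), (a) and (b), and conjugating, we find the following bounds at points with $x=f=0$:
\begin{equation}\label{eq:visible}
\begin{array}{c|c|c|c}
e\neq0&p&\lambda&\text{weights of }F\\ \hline
\langle s_2^\vee,s_3^\vee\rangle&0&(2,-1,-1;1)&[-n-2,\ n+1]\\
\langle s_1^\vee\rangle&0&(2,-1,-1;-2)&[-n-2,\ n+3]\\
\langle s_3^\vee\rangle&s_2^2&(1,0,-1;1)&[-t_{-1},\ t_1]\\
\langle s_1^\vee\rangle&s_2^2&(1,0,-1;-1)&[-t_1,\ t_{-1}]
\end{array}
\end{equation}
We claim that the same bounds hold at $e=0$. The first two rows then give (W1), since $|a|\le1$, and the third row is (W2).

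Restrict $F$ to the space of points $(0,e,0,p)$, with $p=0$ or $p=s_2^2$ fixed. Here $W=0$, and we may choose a minimal model $M\otimes\CC[e]$, where $M$ is the cohomology at $e=0$. Let $\lambda$ fix $p$, and let $L$ be its fixed subspace in $S^\vee\otimes\chi$. Let $M_w\neq0$ be a $\lambda$-weight space. Then $M_w\otimes\CC[L]$ is a direct summand of the restriction of the complex to $L$. Call $w$ \emph{visible} if this summand is not exact on $L\setminus0$. Visible weights obey \eqref{eq:visible}. By minimality:
\begin{itemize}
\item if $\dim L=1$ and $w$ is not visible, then $a$ takes at least two values on $M_w$;
\item if $\dim L=2$ and $w$ is not visible, then $a$ takes both values $\pm1$ on $M_w$.
\end{itemize}
The second assertion holds because a nonzero minimal complex on $\PP^1$ built from two consecutive line bundles is never exact.

\textbf{Step 2: the bounds at the origin.}
Let $\phi(c)$ and $\psi(c)$ be the maximum and the minimum of $m+ca$ on $M$.

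If $\phi(1)$ is not visible, it is attained at a weight with $a=-1$. Then $\phi(-2)=\phi(1)+3$, and $\phi(-2)$ is attained only with $a=-1$. So it is visible, which gives $\phi(-2)\leq n+3$ and $\phi(1)\leq n$. If $\phi(1)$ is visible, then $\phi(1)\leq n+1$. In this case, either $\phi(-2)$ is visible, or it is attained with some $a\geq0$, and then $\phi(-2)\leq\phi(1)$. In all cases $\phi(1)\leq n+1$ and $\phi(-2)\leq n+3$.

Likewise, if $\psi(1)$ is not visible, it is attained with $a=1$. Then $\psi(-2)=\psi(1)-3$ is visible. If $\psi(1)$ is visible and $\psi(-2)$ is not, the latter is attained with some $a\leq0$, so $\psi(-2)\geq\psi(1)$. In all cases $\psi(1),\psi(-2)\geq-n-2$.

\textbf{Step 3: the bounds at $z_0$.}
Now let $\phi(c)$ be the largest $(1,0,-1;c)$-weight of $F$ at $z_0$, if there is any. By the transposition of $s_1$ and $s_3$, it suffices to show that $\phi(c)\leq t_c$ for $c=\pm1$. We have $\phi(c)\leq\phi(0)+1$. If equality holds, then $\phi(c)$ is attained only with $a=c$. It is then visible, so $\phi(c)\leq t_c$.

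For $c=0$ the fixed line is $\langle s_2^\vee\rangle$. Its nonzero points violate \eqref{eq:pe}, so $F$ is exact there and $\phi(0)$ is not visible. Hence $\phi(0)$ is attained with some $a\neq0$, and the equality $\phi(c)=\phi(0)+1$ holds for at least one sign. If it fails for the sign $c$, it holds for $-c$, and
\[
\phi(c)\leq\phi(0)\leq t_{-c}-1\leq t_c .\qedhere
\]
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:flop}}
The first assertion is in Lemma \ref{lem:quotients}. The variety $X_+$ is smooth and affine over $Z$. So the line bundles $\Oc(k)$ with $k\gg0$, twisted by all characters of $\CC^*$, generate $D^b([X_+/\CC^*])$ as a thick subcategory. By (F1) and Propositions \ref{prop:faithful} and \ref{prop:lift}, restriction is an equivalence $\Wc\simeq D^b([X_+/\CC^*])$. Restricting to $\fR_-$, we get a fully faithful functor
\[
\Phi:D^b([X_+/\CC^*])\longrightarrow D^b([X_-/\CC^*]),
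\]
linear over $[B^\vee/\CC^*]$.

We conclude with the usual Calabi--Yau argument. The functor $\Phi$ has a right adjoint, since $X_\pm$ are smooth varieties, projective over $B^\vee$. The canonical bundle of $X_-$ is trivial up to a character, and the image of $\Phi$ is stable under characters. By Grothendieck duality over $B^\vee$, the right orthogonal of the image is also its left orthogonal. So the target is the direct sum of the image and its orthogonal.

The line bundles $\Oc(k)$ are indecomposable, and there are nonzero morphisms between consecutive ones. Hence they all lie in one summand, together with their twists by characters. As they generate, the other summand is zero. Since $\Phi\neq0$, it is an equivalence. \qed

\section{Calabi--Yau pairs in \texorpdfstring{$OG(2,V)$}{OG(2,V)}}

\subsection{Properties of the zero loci}
Put $d=n-5=\dim Z-\rk\Ec$. For $(\omega,\alpha)\in B$ define
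\[
\beta_\pm:V\longrightarrow\wedge^2V^\vee,\qquad v\longmapsto\omega(\cdot,\cdot,v)\pm\alpha\wedge q(\cdot,v).
\]
By \eqref{eq:sections}, the image of $\beta_\pm$ is a space of linear equations defining $Y_\pm$ in $Z$. In this subsection we drop the sign when it plays no role.

\begin{lemma}\label{lem:koszul}
If $\sigma$ is a regular section, then $\omega_Y\simeq\Oc_Y$, $H^\bullet(\Oc_Y)=\CC\oplus\CC[-d]$ and $H^\bullet(\Oc_Y(1))=\coker\beta$.
\end{lemma}

\begin{proof}
The first assertion is adjunction. By Bott's theorem on $Z$, the bundle $\Sym^i\Uc(-k)$ is acyclic if $2\leq k\leq n-4$ or $1\leq k+i\leq n-5$. The Koszul complex of $\sigma$ has terms $\wedge^j\Qc(-j)$, and $\wedge^j\Qc$ is resolved by the bundles $\wedge^{j-i}V\otimes\Sym^i\Uc$ with $0\leq i\leq j$.

It follows that $\wedge^j\Qc(-j)$ is acyclic for $1\leq j\leq n-4$. For $j=n-3$ it is Serre dual to $\Qc(-1)$, and for $j=n-2$ it is $\omega_Z$. This computes $H^\bullet(\Oc_Y)$.

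Since $n\geq8$, the bundle $\wedge^j\Qc(1-j)$ is acyclic for $2\leq j\leq n-3$. For $j=n-2$ it equals $\Oc(4-n)$, which is acyclic too. Finally, $H^\bullet(\Qc)=V$ and $H^\bullet(\Oc(1))=\wedge^2V^\vee$, and the map between them is $\beta$.
\end{proof}

Let $E=\PP(\Qc(-1))$ be the variety of flags $U\subset\Lambda$, with $U\in Z$ and $\dim\Lambda=3$. The sections $\sigma_+$ define a morphism $\varphi:E\to\PP(B^\vee)$. Let $M_\pm\subset E$ be the divisor defined by $\sigma_\pm$. Let $E_0\subset E$ be the locus where $q|_\Lambda=0$. It is a $\PP^2$-bundle over $OG(3,V)$, and it has codimension three.

\begin{lemma}\label{lem:small}
The morphism $\varphi$ embeds $E\setminus E_0$. Its other fibers are the fibers of $E_0\to OG(3,V)$. The kernel of $d\varphi$ has dimension at most two everywhere.
\end{lemma}

\begin{proof}
Write $q|_\Lambda=e\otimes f+f\otimes e$ with $U=\ker e$. By Lemma \ref{lem:quotients}, $\varphi$ sends the flag to the pair $(\Lambda,e\wedge f)$. The pairs $(\Lambda,\eta)$ with $\eta\in\wedge^2\Lambda^\vee$ form a locally closed subvariety of $\PP(\wedge^3V\oplus V)$. The tensor $e\otimes f$ is recovered from $q|_\Lambda$ and $e\wedge f$. Outside $E_0$ it has rank one, and gives $U$ as a regular function of the pair. Everywhere, $\ker d\varphi$ is tangent to the plane $\PP(\Lambda^\vee)$.
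\end{proof}

\begin{lemma}\label{lem:picard}
If $Y$ is smooth of dimension $d$, then $H^i(Z,\ZZ)\simeq H^i(Y,\ZZ)$ for $i<d$. In particular, $\Pic(Y)=\ZZ\cdot\Oc(1)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:small}, the smooth variety $E\setminus M$ has a proper semismall morphism to an affine space. So it has the homotopy type of a CW complex of dimension at most $\dim E=3n-10$ \cite[Part II, Theorem 1.1*]{GM}. It is an affine space bundle over $Z\setminus Y$. By Lefschetz duality,
\[
H^i(Z,Y;\ZZ)=H_{4n-14-i}(Z\setminus Y,\ZZ)=0\qquad\text{for }i\leq n-5=d .
\]
The last assertion follows from $d\geq3$ and Lemma \ref{lem:koszul}.
\end{proof}

\begin{lemma}\label{lem:nodes}
There is an open set $B^\circ\subset B$, with complement of codimension at least two, over which $Y_+$ and $Y_-$ have dimension $d$ and at most ordinary double points.
\end{lemma}

\begin{proof}
By symmetry it is enough to treat $Y_+$. Consider the pairs in $E\times B$ consisting of a section and a singular point of the corresponding divisor $M$. By Lemma \ref{lem:small}, those lying over $E_0$ form a set of dimension at most
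\[
(\dim E-3)+\dim B-(\dim E-1)=\dim B-2 .
\]
Those lying over $E\setminus E_0$ form a vector bundle $I$ of total dimension $\dim B-1$. At a point of $I$, the Hessian is degenerate exactly when $I\to B$ is not an immersion. The image of this locus has codimension at least two. This is clear if the locus is a proper subset of $I$, and follows from generic smoothness otherwise. So, outside codimension two, $M$ has only ordinary double points.

Let $y\in Y$ be a point where $d\sigma$ is not surjective. The singular points of $M$ over $y$ form the projective space $\PP((\coker d\sigma)^\vee)$, so $d\sigma$ has corank one. In suitable local coordinates $\sigma=(y_1,\dots,y_{n-3},g)$, and $M$ has equation $\sum v_iy_i+g$. This has an ordinary double point exactly when $g|_{y_1=\dots=y_{n-3}=0}$ has one.
\end{proof}

\subsection{Isomorphisms between the two families}
We show that an isomorphism between general members would extend over $B^\circ$, and would then identify the linear maps $\beta_+$ and $\beta_-$.

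\begin{theorem}\label{thm:nonbirational}
For general $(\omega,\alpha)\in B$, the varieties $Y_+$ and $Y_-$ are not birational.
\end{theorem}

\begin{proof}
A birational map of Calabi--Yau manifolds is an isomorphism in codimension one. By Lemma \ref{lem:picard}, a birational map $Y_+\dashrightarrow Y_-$ preserves $\Oc(1)$, hence is an isomorphism of polarized varieties. Let $\Yc_\pm\to B^\circ$ be the two families. Let $\mathcal I\to B^\circ$ be the scheme of polarized isomorphisms between their fibers, which is separated and of finite type. We must show that it does not dominate $B^\circ$.

We first check that $\mathcal I\to B^\circ$ is proper, by the standard extension of \cite{MM} to canonical singularities. Pull back both families to a discrete valuation ring, and suppose that the polarized generic fibers are identified. The special fibers $Y_{\pm,0}$ are connected with canonical singularities. So the pairs $(\Yc_\pm,Y_{\pm,0})$ are plt, by inversion of adjunction. Their log canonical sheaves are trivial, and their generators differ by a unit times the $k$-th power of a uniformizer. The log discrepancies of each special fiber with respect to the other pair are $k$ and $-k$. Both are nonnegative, so $k=0$. The plt condition then forces the two special fibers to define the same valuation. The map is thus an isomorphism in codimension one preserving the polarizations, hence an isomorphism.

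The polarized automorphism groups of the fibers are therefore proper and affine, hence finite. They are reduced, since the characteristic is zero. So $\mathcal I\to B^\circ$ is finite and unramified. Suppose that a component of $\mathcal I$ dominates $B^\circ$. With its reduced structure it is a finite \'etale cover, because $B^\circ$ is normal. By Lemma \ref{lem:nodes}, $B^\circ$ is simply connected and has trivial Picard group. Hence there is an isomorphism $(\Yc_+,\Oc(1))\simeq(\Yc_-,\Oc(1))$ over all of $B^\circ$.

Regard $\beta_\pm:V\otimes\Oc_B\to\wedge^2V^\vee\otimes\Oc_B$ as matrices of linear forms on $B$. By Lemma \ref{lem:koszul}, their cokernels are isomorphic over $B^\circ$. The maps $\beta_\pm$ drop rank in codimension at least $\binom{n-1}2-(n-1)\geq3$. Their cokernels have projective dimension one, so they are reflexive, and the isomorphism extends to $B$. Now compare the minimal free resolutions at the origin and take linear terms. We obtain constant matrices $g_1\in GL(V)$ and $g_2\in GL(\wedge^2V^\vee)$ with
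\[
g_2\,\beta_+=\beta_-\,g_1\qquad\text{for all }(\omega,\alpha)\in B .
\]
For $\alpha=0$, this shows that every $3$-form annihilated by $v$ is annihilated by $g_1v$. So $g_1v$ is proportional to $v$ for all $v$, and $g_1$ is a scalar. Then $g_2$ is the same scalar. For $\omega=0$ we get $\alpha\wedge q(\cdot,v)=-\alpha\wedge q(\cdot,v)$ for all $\alpha$ and $v$, which is false.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:pairs}}
The sections $\sigma_+$ generate $\Ec$, so $Y_+$ is smooth of dimension $d$ for general $(\omega,\alpha)$. The variety $Y_-$ is the member of the same family with parameter $(\omega,-\alpha)$. Thus (1) follows from Lemmas \ref{lem:koszul} and \ref{lem:picard}, and (4) is Theorem \ref{thm:nonbirational}.

For (2), let $X_\pm^0\subset X_\pm$ be the zero divisor of the function $\sigma_\pm$. The equivalence of Theorem \ref{thm:flop} is linear over $[\mathbb A^1/\CC^*]$, through the linear form $(\omega,\alpha)$ on $B^\vee$. Base change to the origin gives an equivalence between the quasi-coherent derived categories of $[X_\pm^0/\CC^*]$, which commutes with pushforward to $[X_\pm/\CC^*]$. It preserves perfect complexes, since they are the compact objects. It preserves bounded coherent complexes, since they are the objects with perfect pushforward. So the $\CC^*$-equivariant singularity categories of $X_+^0$ and $X_-^0$ are equivalent. By Isik's theorem \cite{Isik}, for regular sections $\sigma_\pm$ these categories are $D^b(Y_+)$ and $D^b(Y_-)$.

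For (3), the exchange of $e$ and $f$ is an involution of $E\setminus E_0$, which maps $M_+\setminus E_0$ onto $M_-\setminus E_0$. On $E_0$ both divisors are defined by $\omega|_\Lambda=0$. Hence $[M_+]=[M_-]$. Projecting to $Z$ gives
\[
[M_\pm]=[Z]\,[\PP^{n-4}]+[Y_\pm]\,\LL^{n-3},
\]
and $n-3=d+2$. \qed

\end{document}
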